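# Arnold's chord conjecture for contact manifolds with a periodic Reeb flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose a closed contact manifold admits a contact form with periodic Reeb flow. We prove that, for every contact form, every closed Legendrian has a Reeb chord, and we give the sharp bound on its length. This settles three problems left open by Shelukhin. More generally, we prove the chord conjecture for strongly fillable contact manifolds carrying a compact family of contactomorphisms that moves every point transversally to the contact structure. This yields the conjecture for cosphere bundles of all compact homogeneous spaces and biquotients. The proof adapts Stalljohann's homotopy stretching argument with a point constraint.

## 1. Introduction

Throughout, $(Y,\xi)$ is a closed, connected, cooriented contact manifold of dimension $2n-1\ge3$. A *chord* of a Legendrian $\Lambda$ for a contact form $\alpha$ is a Reeb trajectory $[0,T]\to Y$ with $T>0$ and both ends on $\Lambda$. We call $T$ its *length*. Arnold's chord conjecture [Ar] *holds for $Y$* if every closed Legendrian has a chord for every contact form defining $\xi$.

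### Previous results

The conjecture is known for:

- boundaries of subcritical Weinstein domains (Mohnke [Mo]) and of Liouville domains with vanishing symplectic cohomology (Zhou [Zh]);
- all 3-manifolds (Hutchings–Taubes [HT]);
- boundaries of "$n$-invertible" Liouville domains, and $S^*N$ when $N$ is the target of a submersion from a product of spheres (Broćić–Cant [BC]);
- several 5-dimensional cosphere bundles and their connected sums (Guo–Zhou [GZ]).

The best results for periodic Reeb flows are due to Shelukhin [Sh]. He proves the conjecture for links of weighted homogeneous hypersurface singularities. He also proves it for prequantization bundles that are Liouville fillable, or whose base is aspherical, or whose base is monotone with minimal Chern number at least 2. For an arbitrary prequantization bundle he treats relatively spin Legendrians. If $\alpha=f\alpha_0$ with $\alpha_0$ of period 1, his length bound is $2\max f$.

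Shelukhin leaves three problems open: to remove the spin hypothesis, to treat all periodic Reeb flows, and to remove the factor 2. He also reports related forthcoming work of Zhou.

### New results

**Theorem A.** *Suppose $\xi=\ker\alpha_0$, where the time-one Reeb flow of $\alpha_0$ is the identity. Then for every smooth $f>0$, every closed Legendrian has a chord for $f\alpha_0$ of length at most $\max f$.*

This solves all three problems. The circle action need not be free, and the Legendrian need not be orientable. The theorem covers all prequantizations of symplectic manifolds and orbifolds, and hence all closed Sasakian manifolds. The bound is attained by a fibre of the unit cosphere bundle of a round sphere.

Let $P$ be a closed connected manifold. Call a smooth family $(g_p)_{p\in P}$ of coorientation-preserving contactomorphisms *transverse* if, for every $y\in Y$, the pullback of $\alpha$ under $p\mapsto g_p(y)$ is nowhere zero on $P$. Positive loops are examples. So are actions of compact connected Lie groups with nowhere vanishing moment map.

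**Theorem B.** *Suppose $Y$ is strongly fillable and admits a transverse family. Then for each contact form $\alpha$ there is a constant $T_\alpha$ such that every closed Legendrian has a chord of length at most $T_\alpha$. For a positive loop based at the identity, with contact Hamiltonian $h_t$ relative to $\alpha$, one can take $T_\alpha=\int_0^1\max_Y h_t\,dt$.*

**Corollary C.** *Let $N$ be a closed connected manifold of dimension at least 2 that is the target of a submersion from a compact Lie group. Then the chord conjecture holds for $S^*N$, with a uniform length bound for each contact form.*

This includes all homogeneous spaces and biquotients of compact Lie groups.

Let $SY=(0,\infty)\times Y$ with $\lambda=r\alpha$. For a closed connected Lagrangian $L\subset SY$, let $\Gamma(L)\subset\mathbb R$ be the group of periods of $\lambda|_L$, and put
$$\rho(L)=\inf\big(\Gamma(L)\cap(0,\infty)\big)\in[0,\infty].$$
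For a compactly supported Hamiltonian, put $\|H\|=\int(\max H_s-\min H_s)\,ds$.

**Theorem D.** *If $Y$ is strongly fillable, no compactly supported Hamiltonian on $SY$ with $\|H\|<\rho(L)$ displaces $L$.*

In the language of [Sh], strongly fillable manifolds are of *displacement type*. Shelukhin conjectures this for all tight contact manifolds, and proves it for several classes including the Liouville fillable and the hypertight ones.

### Method

Stalljohann [St], building on [AF, AH], finds closed orbits of perturbed Zoll forms as follows. He starts with a Floer problem that has exactly one solution through a prescribed point. He then switches a deformation on for a long time and off again. A solution through the point persists, and its action is trapped in a fixed window. The deformation must be small, because compactness requires the energy to stay below the Zoll period.

We apply this scheme to strips with moving boundary conditions, as in [Oh], on the Lagrangian that Mohnke builds from a chord-free Legendrian. Two further ingredients are needed.

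1. We measure energy with a degenerate form that vanishes on the filling. The filling then imposes no energy threshold.
2. We replace the Lagrange multiplier of [St] by a finite-dimensional *feedback*: the solution steers the deformation so that its own action increases.

The only non-classical inputs are the two cited theorems in §2. They are not needed for Liouville fillings, and in particular not for Corollary C (Remark 4.2).

## 2. A mod 2 degree

A *derived orbifold* $(\mathcal U,\mathcal E,\mathcal S)$ consists of an effective orbifold, an orbifold vector bundle and a continuous section. Its virtual dimension is $\dim\mathcal U-\operatorname{rk}\mathcal E$. It is *normally complex* if the nontrivial parts of the isotropy representations on $T\mathcal U$ and $\mathcal E$ carry invariant complex structures, compatibly between strata [BX, §2.3].

Call a zero of $\mathcal S$ *simple* if it has trivial isotropy and $\mathcal S$ is a linear projection in suitable topological coordinates near it.

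**Theorem 2.1** (Bai–Xu [BX, Theorem 1.1], following Fukaya–Ono and Parker). *Let $(\mathcal U,\mathcal E,\mathcal S)$ be normally complex, without boundary, and of virtual dimension 1. Then $\mathcal S$ can be approximated, uniformly on compact sets, by smooth sections whose zeros with trivial isotropy are transverse and form a closed subset of $\mathcal U$.*

Closedness holds because the frontier of this part of the zero set has codimension at least 2.

**Theorem 2.2** (Rabah [R2, Theorem 2.9], building on [AMS, R1]). *Let $L_0,L_1$ be transverse closed connected Lagrangians in a closed symplectic manifold, and let $J'$ be a tame almost complex structure. Let $\beta$ be a homotopy class of strips between two distinct points of $L_0\cap L_1$. Then the moduli space of stable $J'$-holomorphic strips in class $\beta$ is the zero set of a normally complex derived orbifold with corners.*

This statement has no spin hypothesis, and we use no orientations. We use it with the standard properties of the global Kuranishi charts constructed there:

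- the virtual dimension is the Fredholm index minus one;
- zeros on the boundary are broken or have a boundary node;
- regular strips with smooth domain are simple zeros.

**Lemma 2.3.** *Let $\mathcal N$ be the zero set of a normally complex derived orbifold without boundary, of virtual dimension $d$. Let $f:\mathcal N\to\mathbb R^d$ be continuous and proper. Suppose some $y_0$ has a single preimage $n_0$, which is a simple zero at which $f$ is a local homeomorphism. Then $f$ is onto.*

*Proof.* Suppose $y_1\notin f(\mathcal N)$, and put $y_t=(1-t)y_0+ty_1$. Choose a precompact open neighbourhood $\mathcal O\subset\mathcal U$ of the compact set $f^{-1}\{y_t:-1\le t\le2\}$. Extend $f$ continuously to $\mathcal U$. The section
$$\Sigma(x,t)=(\mathcal S(x),\,f(x)-y_t)$$
of $\mathcal E\oplus\mathbb R^d$ over $\mathcal U\times\mathbb R$ defines a normally complex derived orbifold of virtual dimension 1.

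It has no zero on $\partial\mathcal O\times[-1,2]$ or on $\overline{\mathcal O}\times\{1\}$. Its only zero on $\overline{\mathcal O}\times\{0\}$ is $n_0$. In coordinates $(a,c)$ with $\mathcal S=a$, the homotopy $(a,f(\sigma a,c)-y_0)$, $0\le\sigma\le1$, shows that this zero has local degree $\pm1$.

Approximate $\Sigma$ closely as in Theorem 2.1. Let $t_0$ near $0$ be a regular value of $t$ on the set of zeros with trivial isotropy. The part of that set in $\mathcal O\times[t_0,1]$ is a compact 1-manifold. Its boundary is the set of all zeros in $\mathcal O\times\{t_0\}$, which lie in a small ball about $n_0$. By the local degree, their number is odd. This is impossible. ∎

## 3. The ambient manifold

Our convention is $\iota_{X_H}d\lambda=-dH$. Fix a cylindrical almost complex structure $J_0$ on $SY$. Thus $J_0$ is dilation invariant, sends $r\partial_r$ to the Reeb field, and restricts to a $d\alpha$-compatible structure on $\xi$. Norms on $SY$ refer to the metric $d\lambda(\cdot,J_0\cdot)$.

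By monotonicity and scaling, there is $c_0>0$ with the following property. A nonconstant compact connected holomorphic curve that meets $\{r=R/2\}$, and has no boundary in $\{R/4<r<R\}$, has area at least $c_0R$ in that region.

Assume $Y$ is strongly fillable. Fix a compact set $Q\subset SY$, a number $E>0$, a closed connected Lagrangian $L\subset\operatorname{int}Q$, and a point $x_0\in L$. Choose $\varepsilon$ and $R$ with
$$Q\subset\{2\varepsilon<r<R/4\},\qquad c_0R>E.$$

Every closed contact manifold has a symplectic cap [EH, CE, La]. After rescaling the filling and the cap and adding pieces of $SY$ to them, we obtain a closed symplectic manifold
$$(M,\omega)=W\cup\big([\varepsilon,R]\times Y\big)\cup Z,$$
where $W$ is the filling, $Z$ is the cap, and $\omega=d\lambda$ on the collar.

Choose a Darboux chart centred at $x_0$ in which $L=\mathbb R^n\subset\mathbb C^n$ and $J_0(x_0)=i$. Make a $C^0$-small compatible change of $J_0$ in a small ball inside $Q$, so that it equals $i$ near $x_0$. Extend the result to an $\omega$-compatible $J$ on $M$.

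Let $\chi\ge0$ be nondecreasing, zero near $\varepsilon$, and equal to $r$ for $r\ge2\varepsilon$. Put $\lambda_0=\chi(r)\alpha$, extended by zero over $W$. Define a closed 2-form by
$$\omega_0=d\lambda_0\ \text{ on }M\setminus Z,\qquad \omega_0=\omega\ \text{ on }Z.$$
On the collar, $\omega_0=\chi'\,dr\wedge\alpha+\chi\,d\alpha$. Hence every $J$-holomorphic map $u(s,t)$ satisfies
$$\omega_0(\partial_su,\partial_tu)\ge0\ \text{ everywhere},\qquad |du|^2\le4\,\omega_0(\partial_su,\partial_tu)\ \text{ where }2\varepsilon\le r(u)\le R.\tag{1}$$

## 4. Stretching with feedback

**Proposition 4.1.** *In the setting of §3, assume $\rho(L)>E$. Let $d\ge1$ and $S,B>0$. Suppose we are given:*

- *Hamiltonians $H^q_s$, smooth in $(q,s)\in\mathbb R^d\times\mathbb R$, supported in $Q$ and zero for $s\notin[0,S]$, with flows $\phi^q_s$, such that $\|H^q\|\le E$ for $|q|\le B+1$;*
- *a continuous map $w:\mathbb R^d\times C^0([0,S],Q)\to\mathbb R^d$ with $|w|\le B$.*

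*Then there exist $q\in\mathbb R^d$ and a $J$-holomorphic map $u:(-\infty,S]\times[0,1]\to M\setminus Z$, converging exponentially to $x_0$ as $s\to-\infty$, such that*
$$u(s,0)\in L,\qquad u(s,1)\in\phi_s^q(L),\qquad q=w\big(q,u(\cdot,1)\big).$$
*Moreover, for all $s\le S$, the energy and the action*
$$e(s)=\int_{(-\infty,s]\times[0,1]}u^*\omega_0,\qquad A(s)=e(s)+\int_{-\infty}^sH^q_{s'}(u(s',1))\,ds'$$
*satisfy $e(s)\le E$ and $A(s)\le E$.*

*Proof.*

**Step 1: the moduli space.** Choose a smooth compactly supported $b:\mathbb R\to\mathbb R$ with $b\le0$ on $(-\infty,0]$ and $b(s)=s$ on $[0,S]$. Take it nondecreasing on $[0,S+1]$ and nonincreasing afterwards. Choose a smooth $\nu:\mathbb R^d\to[0,1]$ equal to 1 for $|q|\le B$ and to 0 for $|q|\ge B+1$.

Let $\mathbb D\subset\mathbb{CP}^1$ be the closed upper half-plane. Identify $\mathbb D\setminus\{0,\infty\}$ with $\mathbb R\times[0,1]$ by $z=e^{\pi(s+it)}$. Choose a smooth $\tau:\mathbb{CP}^1\to\mathbb R$ that vanishes near $0$ and $\infty$, vanishes on $\{t=0\}$, and equals $b(s)$ on $\{t=1\}$. On $\mathbb{CP}^1\times M$ put
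$$\Psi_q(z,x)=\big(z,\phi^q_{\nu(q)\tau(z)}(x)\big),\qquad J_q=\Psi_q^*(i\oplus J).$$
Each $J_q$ is block triangular, with $\omega$-compatible fibre part. So all $J_q$ are tamed by a product symplectic form for which $\mathbb{CP}^1$ has large area.

Let $\mathcal N$ be the space of pairs $(q,\mathbf u)$, where $\mathbf u$ is a stable $J_q$-holomorphic disc with boundary on $\partial\mathbb D\times L$. We require $\mathbf u$ to lie in the homology class of $\mathbb D\times\{x_0\}$ and to have one boundary marked point, mapped to $(0,x_0)$.

By Gromov compactness [Fr], the map $q:\mathcal N\to\mathbb R^d$ is proper. For $|q|\ge B+1$, the projection of $\mathbf u$ to $M$ is $J$-holomorphic with zero $\omega$-area. So the only element over such a $q$ is the constant section $x_0$.

The projection to $\mathbb{CP}^1$ is holomorphic and represents $[\mathbb D]$. Hence one component of $\mathbf u$ is the graph of a map $\hat u:\mathbb D\to M$, and all others lie in fibres. Applying $\Psi_q$ and projecting to $M$, we get a $J$-holomorphic map $u$ with
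$$u(s,0)\in L,\qquad u(s,1)\in\phi^q_{\nu(q)b(s)}(L),$$
together with $J$-holomorphic sphere and disc bubbles.

**Step 2: energy and bubbling.** Write $\Phi(\sigma,x)=\phi^q_\sigma(x)$ and $G(\sigma,x)=H^q_\sigma(\Phi(\sigma,x))$. Since $\omega_0=\omega$ near $Q$,
$$\Phi^*\omega_0=\omega_0+d(G\,d\sigma).$$
The form $\omega_0$ is closed, vanishes on $L$, and integrates to zero over $\mathbb D\times\{x_0\}$. Put $K_s=\nu(q)\,b'(s)\,H^q_{\nu(q)b(s)}$. Stokes' theorem gives
$$\int_{\mathbb D}u^*\omega_0+\sum_{\text{bubbles }v}\int v^*\omega_0=-\int_{\mathbb R}K_s(u(s,1))\,ds\le\int_{\mathbb R}\max(-K_s)\,ds\le E.\tag{2}$$
The last inequality holds because $\nu(q)b$ runs through part of $[0,S]$ once upwards and once downwards. By (1), every term on the left is nonnegative. We draw four conclusions.

(a) *The configuration avoids $Z$.* It is connected and has boundary in $Q$. Since $c_0R>E$, it cannot reach $\{r=R/2\}$.

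(b) *There is no nonconstant disc bubble.* Its boundary would lie on a Hamiltonian image of $L$ in $Q$, whose period group is $\Gamma(L)$. By (a) and Stokes, its $\omega_0$-area would belong to $\Gamma(L)$. By (1) and (2), that area would lie in $(0,E]$. This contradicts $\rho(L)>E$.

(c) *Sphere bubbles have zero $\omega_0$-area*, because $\omega_0$ is exact on $M\setminus Z$. By (1), nonconstant spheres avoid $Q$.

(d) *There is no boundary node.* A tree attached at a boundary point of the main component starts at a point of $Q$. By (b) and (c), the whole tree is constant. It carries at most one marked point, so it is unstable.

Consequently, convergence in $\mathcal N$ implies $C^\infty$-convergence of $u$ near $\partial\mathbb D$, and nodes stay uniformly away from $\partial\mathbb D$.

**Step 3: a chart for $\mathcal N$.** To apply Theorem 2.2, we identify $\mathcal N$ with an open set of strips for a transverse pair of Lagrangians.

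Let $L'$ be a small product torus in the Darboux chart. Choose its circle factors transverse to $\mathbb R$, each containing a segment of $i\mathbb R$ about $0$. Then $L'$ is transverse to $L$. Choose $\delta>0$ so that $J=i$, $L=\mathbb R^n$ and $L'=i\mathbb R^n$ on $\{|x|<3\delta\}$.

By Step 2 and compactness, there are $a,c>0$ with $5ac<\delta$ such that $\tau=0$ on $\{|z|\le4a\}$ and the following holds. On $\mathbb D_{4a}=\mathbb D\cap\{|z|\le4a\}$, every element of $\mathcal N$ has no nodes and satisfies $|\hat u(z)|\le c|z|$.

The function $\zeta=\sqrt{1-a/z}$ maps $\mathbb{CP}^1\setminus[0,a]$ biholomorphically onto the right half-plane. It maps $\mathbb D$ onto the closed first quadrant, sending $(0,a)$ to $i\mathbb R_{>0}$ and $\partial\mathbb D\setminus[0,a]$ to $\mathbb R_{>0}$. Let $\sigma_1(z)\in[0,1]$ be a cutoff equal to 1 for $|z|\le2a$ and to 0 for $|z|\ge3a$. Put
$$\psi=\exp(\sigma_1\log\zeta),\qquad \mu=\bar\partial\psi/\psi.$$
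The form $\mu$ is supported in $\{2a\le|z|\le3a\}$, and $|\psi\hat u|<\delta$ on $\mathbb D_{4a}$. Let $\sigma_2$ be a cutoff on $M$, equal to 1 on $\{|x|\le2\delta\}$ and supported in $\{|x|<3\delta\}$.

Consider $X=\mathbb{CP}^1_\zeta\times(\mathbb{CP}^1)^d\times M$ with the transverse Lagrangians
$$L_0=(\mathbb{RP}^1)^{d+1}\times L,\qquad L_1=(i\mathbb{RP}^1)^{d+1}\times L'.$$
Regard $\{|z|\ge2a\}$ as a disc in $\mathbb{CP}^1_\zeta$. By Gromov's graph construction [Gr], there is an almost complex structure $J'$ on $X$ whose holomorphic sections $(\eta_1,\dots,\eta_d,u')$ are the solutions of these equations:

- $\bar\partial\eta_j=\mu\,\eta_j$ for every $j$;
- over $\{|z|\ge3a\}$, the graph of $u'$ is $J_q$-holomorphic, where $q_j=\log|\eta_j|$;
- elsewhere, $\bar\partial_Ju'=\mu\,\sigma_2(u')\,u'$.

The structure $J'$ is smooth where some $\eta_j\in\{0,\infty\}$, because $J_q=i\oplus J$ for large $|q|$. As in Step 1, it is tamed by a product form.

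Send $(q,\mathbf u)\in\mathcal N$ to the strip
$$\big(\zeta,\ e^{q_1}\psi,\dots,e^{q_d}\psi,\ \psi\hat u\big),\tag{3}$$
with the same sphere bubbles. Here $\psi\hat u$ is computed in the chart on $\mathbb D_{4a}$ and means $\hat u$ elsewhere. This is a stable $J'$-holomorphic strip for $(L_0,L_1)$, with ends $(\infty,\dots,\infty,x_0)$ and $(0,\dots,0,x_0)$.

We claim that (3) is a homeomorphism onto an open set of stable strips. Take a stable strip close to one in the image. It is unbroken and has no boundary node. Its first coordinate covers the quadrant once, and we use this coordinate to parametrize it.

Each $\eta_j\zeta/\psi$ is a holomorphic strip covering the quadrant once, so it is a positive multiple of $\zeta$. Thus $\eta_j=e^{q_j}\psi$ for a constant $q_j$.

The function $u'/\psi$ is holomorphic on $\mathbb D_{4a}\setminus\{0,a\}$ and real on the real axis. It is $O(|z-a|^{-1/2})$ at $a$ and $O(|z|^{1/2})$ at $0$. By Schwarz reflection, both singularities are removable and the value at $0$ is $0$. By the maximum principle, $u'/\psi$ is controlled by its values on $|z|=4a$, where $\psi=1$. So the nearby strip comes from a nearby element of $\mathcal N$, which proves the claim.

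The strips coming from constant sections with $|q|>B+1$ are regular. Indeed, the linearized operator is block triangular with scalar diagonal blocks. There are $d+1$ blocks conjugate to the operator of the standard bigon, each surjective of index 1. There are also $n$ blocks $\bar\partial-\mu$ with boundary conditions $\mathbb R$ and $i\mathbb R$, each of index 0. These are injective: a kernel element divided by $\psi$ is holomorphic on $\mathbb D$, real on $\partial\mathbb D$ and zero at $0$, hence zero. The total index is $d+1$.

These regular strips all lie in one homotopy class $\beta$. Discard from $\mathcal N$ the open and closed set of elements whose strips lie in other classes. Restrict the chart of Theorem 2.2 to an open subset of its interior whose zero set is $\mathcal N$. Then $\mathcal N$ is the zero set of a normally complex derived orbifold without boundary, of virtual dimension $d$. Its points with $|q|>B+1$ are simple zeros.

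**Step 4: the fixed point.** Define
$$f:\mathcal N\to\mathbb R^d,\qquad f(q,\mathbf u)=q-\nu(q)\,w\big(q,u(\cdot,1)|_{[0,S]}\big).$$
This map is continuous by Step 2, and it is proper. If $|y_0|>2B+1$, the only preimage of $y_0$ is the constant section over $q=y_0$, and $f=q$ near it. By Lemma 2.3, $f$ has a zero.

At that zero $|q|\le B$. Hence $\nu(q)=1$, $q=w(q,u(\cdot,1))$, and $K_s=H^q_s$ for $s\le S$. Inequality (2) gives $e(s)\le E$. Since $\max(-K_s)\ge0$, it also gives
$$A(s)\le-\int_s^\infty K_{s'}(u(s',1))\,ds'\le E.\qquad∎$$

**Remark 4.2.** For a Liouville filling, $\omega$ is exact on $M\setminus Z$, so no bubbles occur. Then $\mathcal N$ is the zero set of a smooth Fredholm section of index $d$ that is transverse outside a compact set. A finite-dimensional reduction replaces Step 3, and Sard's theorem replaces Theorem 2.1.

### Long pauses

Suppose $H^q_s=0$ on an interval of length $\ell$ in $[0,S]$. Since $e(S)\le E$, some $s$ in that interval satisfies $\int_0^1\omega_0(\partial_su,\partial_tu)\,dt\le E/\ell$. The path $u(s,\cdot)$ starts on $L$. By (1), for large $\ell$ it cannot leave $\{r>2\varepsilon\}$, and
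$$\operatorname{length}u(s,\cdot)\le2\sqrt{E/\ell}.\tag{4}$$
Note that $(M,J)$ does not depend on $\ell$.

*Proof of Theorem D.* Let $\|H\|\le E<\rho(L)$ with $E>0$. Reparametrize time so that $H$ extends smoothly by zero outside $[0,1]$. Apply Proposition 4.1 with $H^q=H$, $w=0$ and $S=1+\ell$. By (4), the distance from $L$ to $\phi_1(L)$ is at most $2\sqrt{E/\ell}$ for all large $\ell$. So they intersect. ∎

## 5. Bounds on Lagrangian periods

Let $(g_p)$ be a transverse family. Replacing $g_p$ by $g_pg_{p_0}^{-1}$, we may assume $g_{p_0}=\mathrm{id}$. Let $\hat g_p$ be the lift to $SY$ that preserves $\lambda$. For $x\in SY$, let $\theta_x$ be the pullback of $\lambda$ under $p\mapsto\hat g_p(x)$. This is a nowhere vanishing 1-form on $P$.

Fix a compact set $Q_0\subset SY$ and a compactly supported $\chi_0:SY\to[0,1]$ equal to 1 near $Q_0$. For $v\in T_pP$, define a function $\Theta_v$ on $SY$ by
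$$\Theta_v(\hat g_p(x))=\chi_0(x)\,\theta_x(v).$$
All these functions are supported in the compact set $Q=\bigcup_p\hat g_p(\operatorname{supp}\chi_0)$.

For a path $\gamma$ in $P$ starting at $p_0$, put $H^\gamma_s=\Theta_{\dot\gamma(s)}$. A vector field $V$ preserving $\lambda$ has Hamiltonian $\lambda(V)$. Hence the flow of $H^\gamma$ equals $\hat g_{\gamma(s)}$ near $Q_0$.

**Lemma 5.1.** *Let $L\subset Q_0$, and let $(q,u)$ be given by Proposition 4.1, with $H^q=H^\gamma$. Suppose $\gamma=p_0$ on an interval of length $\ell$ in $[0,S]$. Then for some $s$ in that interval, $\operatorname{dist}(A(s),\Gamma(L))=o(1)$ as $\ell\to\infty$, uniformly in $\gamma$ and $u$.*

*Proof.* Write $u(s,1)=\hat g_{\gamma(s)}(x(s))$ with $x(s)\in L$. Then
$$\lambda(\partial_su(s,1))=\lambda(\dot x(s))+H^\gamma_s(u(s,1)).$$
Stokes' theorem gives
$$A(s)=\int_0^1\lambda_0(\partial_tu(s,t))\,dt+\int_{-\infty}^s\big(\lambda(\partial_su(s',0))-\lambda(\dot x(s'))\big)\,ds'.$$
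The second term integrates $\lambda$ along a path in $L$ from $x(s)$ to $u(s,0)$.

Choose $s$ as in (4). Then the first term is $o(1)$, and $x(s)=u(s,1)$ is at distance $o(1)$ from $u(s,0)$. Closing the path by a short arc in $L$ changes the second term by $o(1)$ and turns it into a period. ∎

**Proposition 5.2.** *Let $Y$ be strongly fillable, with a positive loop $(g_t)$ based at the identity and generated by $h_t$. Then every closed connected Lagrangian $L\subset\{r<1\}$ satisfies $\rho(L)\le E:=\int_0^1\max h_t\,dt$.*

*Proof.* Use the family $t\mapsto g_{-t}^{-1}$ on $P=\mathbb R/\mathbb Z$. Differentiating $\hat g_{-t}\circ\hat g_{-t}^{-1}=\mathrm{id}$ and using invariance of $\lambda$ gives
$$\theta_{(r,y)}(\partial_t)=r\,h_{-t}(y).$$
Take $Q_0=L$, and take $\chi_0$ supported in $\{r<1\}$.

Fix a smooth nondecreasing $\kappa:\mathbb R\to[0,1]$, equal to 0 for $s\le0$ and to 1 for $s\ge1$. For $\gamma=\kappa$ we have $H^\gamma\ge0$ and $\|H^\gamma\|\le E$.

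Suppose $\rho(L)>E$. Apply Proposition 4.1 with $H^q=H^\gamma$, $w=0$ and $S=1+\ell$. On $[1,1+\ell]$ we have $\gamma=p_0$ and
$$0<(\min_Lr)(\min h)\le A(s)\le E.$$
This fixed interval has positive distance from $\Gamma(L)$. For large $\ell$, this contradicts Lemma 5.1. ∎

For a general transverse family, no single direction in $P$ need increase the action. The feedback selects one.

**Proposition 5.3.** *Let $Y$ be strongly fillable, with a transverse family. For every compact $Q_0\subset SY$ there is $E$ such that every closed connected Lagrangian $L\subset Q_0$ satisfies $\rho(L)\le E$.*

*Proof.* Choose vector fields $V_1,\dots,V_m$ spanning $TP$, and put
$$F(p,y)=\big(\Theta_{V_1(p)}(y),\dots,\Theta_{V_m(p)}(y)\big)\in\mathbb R^m.$$
By transversality and compactness, there is $c_1>0$ with
$$|F(p,\hat g_p(x))|\ge c_1\qquad\text{for all }p\in P,\ x\in Q_0.\tag{5}$$

Cover $P$ by finitely many closed coordinate balls. For the $i$-th ball, choose a smooth homotopy $\Pi_i:P\times[0,1]\to P$ from the identity to a map sending that ball to $p_0$.

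*The paths.* Let $k$ be an integer to be fixed below, and write $q=(v_1,\dots,v_k)\in(\mathbb R^m)^k$. The path $\gamma_q$ starts at $p_0$. On $[j-1,j]$, for $1\le j\le k$, it solves
$$\dot\gamma_q(s)=\kappa'(s-j+1)\sum_{i=1}^m v_{j,i}\,V_i(\gamma_q(s)).$$
After time $k$ it makes one excursion for each ball. It follows $\Pi_i(\gamma_q(k),\cdot)$, parametrized by $\kappa$, pauses for time $\ell$, and returns the same way. At least one of these pauses takes place at $p_0$.

Put $H^q=H^{\gamma_q}$. The excursions contribute at most a constant $\Delta$ to $\|H^q\|$, where $\Delta$ is independent of $q$, $k$ and $\ell$.

*The feedback.* Define $w=(w_1,\dots,w_k)$ by
$$w_j(q,y)=\int_{j-1}^j\kappa'(s-j+1)\,F(\gamma_q(s),y(s))\,ds.$$
Then $|w|\le B:=\sqrt k\max|F|$. For $|q|\le B+1$,
$$\|H^q\|\le E:=2k(B+1)\max|F|+\Delta+1.$$

Suppose $L\subset Q_0$ has $\rho(L)>E$, and let $(q,u)$ be given by Proposition 4.1. Put $e_j=e(j)-e(j-1)$. Since $w_j=v_j$,
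$$A(j)-A(j-1)=e_j+\langle v_j,w_j\rangle=e_j+|v_j|^2.\tag{6}$$

*Each step gains a definite amount of action.* On the square $[j-1,j]\times[0,1]$, let $\varphi(s,t)=F(\gamma_q(s),u(s,t))$, with $F$ extended by zero to $M$. Since $F$ is supported in $P\times Q$, inequality (1) gives
$$\|d\varphi\|_{L^2}\le C_1\big(|v_j|+\sqrt{e_j}\big).$$
The vector $w_j$ is a weighted mean of $\varphi(\cdot,1)$. The trace and Poincaré inequalities on the unit square therefore give
$$\|\varphi(\cdot,1)-w_j\|_{L^2}\le C_2\|d\varphi\|_{L^2}.$$
By (5), $|\varphi(s,1)|\ge c_1$. Hence
$$c_1\le|v_j|+C_1C_2\big(|v_j|+\sqrt{e_j}\big),$$
and so $e_j+|v_j|^2\ge c_2$ for some $c_2>0$. The constant $c_2$ depends only on $c_1$, $F$, the $V_i$, $\kappa$ and $J_0$. In particular, it is independent of $L$, $k$ and $\ell$.

Fix $k$ with $kc_2\ge\Delta+1$. This fixes $E$ independently of $L$ and $\ell$. Since $A(0)\ge0$, equation (6) gives $A(k)\ge\Delta+1$. The excursions lower $A$ by at most $\Delta$. So $A(s)\in[1,E]$ throughout the pause at $p_0$. For large $\ell$, this contradicts Lemma 5.1. ∎

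## 6. Existence of chords

The following construction is Mohnke's [Mo].

**Lemma 6.1.** *Suppose a closed connected Legendrian $\Lambda$ has no chord of length at most $T$. Let $0\le r_0<1$ and $0<T'<(1-r_0)T$. Then there is a closed connected Lagrangian $L\subset\{r_0<r<1\}$ with $\rho(L)=T'$.*

*Proof.* Let $\varphi^t_\alpha$ be the Reeb flow. By hypothesis, $(y,r,t)\mapsto(r,\varphi_\alpha^t(y))$ embeds $\Lambda\times(r_0,1)\times[0,T]$ in $SY$. It pulls $\lambda$ back to $r\,dt$. Choose a smooth simple closed curve in $(r_0,1)\times(0,T)$ enclosing area $T'$. The image of its product with $\Lambda$ is Lagrangian, with period group $T'\mathbb Z$. ∎

*Proof of Theorem B.* We may assume $\Lambda$ is connected. Take $E$ from Proposition 5.3 for $Q_0=[\tfrac12,1]\times Y$. Lemma 6.1 with $r_0=\tfrac12$ shows that $\Lambda$ has a chord of length at most $2E+1$.

For a positive loop, put $E=\int_0^1\max h_t\,dt$. Proposition 5.2 and Lemma 6.1 with $r_0=0$ give a chord of length at most $T$ for every $T>E$. Chord lengths form a closed set that is bounded away from zero. So there is a chord of length at most $E$. ∎

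*Proof of Theorem A.* The Reeb flow of $\alpha_0$ is a circle action preserving $\xi$ and transverse to it. By Niederkrüger–Pasquotto [NP, Proposition 4.4], every closed contact manifold with such an action is strongly fillable by a smooth manifold. The action is a positive loop whose contact Hamiltonian relative to $f\alpha_0$ is $f$. Apply Theorem B. ∎

*Proof of Corollary C.* Let $\pi:G\to N$ be the submersion. We may assume $G$ is connected. Left translations induce a transverse family on the Liouville fillable manifold $S^*G$.

For a closed connected Lagrangian $L\subset T^*N\setminus0$, put
$$\widetilde L=\{(g,\eta\circ d_g\pi):(\pi(g),\eta)\in L\}\subset T^*G\setminus0.$$
This is a closed Lagrangian, and its Liouville form is pulled back from $L$. So each component $\widetilde L_0$ satisfies $\Gamma(\widetilde L_0)\subset\Gamma(L)$, which gives $\rho(L)\le\rho(\widetilde L_0)$.

If $L$ lies in a fixed compact subset of $T^*N\setminus0$, then $\widetilde L$ lies in a fixed compact subset of $T^*G\setminus0$. Proposition 5.3 therefore bounds $\rho(L)$ uniformly, and Lemma 6.1 finishes the proof. ∎
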